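\documentclass[a4paper,reqno,12pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{Lem}{Lemma}[section]
\newtheorem{Thm}[Lem]{Theorem}
\newtheorem{Cor}[Lem]{Corollary}
\newtheorem*{Def}{Definition}
\theoremstyle{definition}
\newtheorem*{Ex}{Example}
\newtheorem*{Rem}{Remark}
\setlist[enumerate]{label=(\roman*)}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\soc}{soc}
\newcommand{\bHom}{\overline{\Hom}}
\newcommand{\git}{/\!\!/}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
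\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fK}{\mathfrak{K}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sW}{\mathsf{W}}
\newcommand{\Zh}{\mathbb{Z}[\tfrac12]}

\begin{document}

\title{Hall polynomials for Hall modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The structure constants of a Hall module count the isotropic submodules of an orthogonal, symplectic or unitary module which have prescribed type and reduction. We prove that these numbers are given by polynomials for every representation-finite algebra over a finite field of odd characteristic and every duality on its module category. The same holds for finite rings such as $\mathbb{Z}/p^m$. The statement fails already for the Kronecker quiver. It follows that Hall modules of finite type have a generic form and a classical limit. We show that this limit satisfies Young's degenerate Green's theorem, and that it is induced from a finite dimensional representation of a symmetric Lie subalgebra.
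\end{abstract}

\maketitle

\section*{Introduction}

The Hall algebra of a finite ring $\Lambda$ records the number $F^W_{U,V}$ of submodules of $W$ of type $U$ and cotype $V$. For quotients of discrete valuation rings, Hall proved that this number is a polynomial in the cardinality $q$ of the residue field \cite[Chapter II]{Mac}. Ringel proved the same for representation-directed algebras and conjectured it for all representation-finite algebras \cite{Rin90}. Further cases and variants appear in \cite{Guo}, \cite{Peng}, \cite{Fu}, \cite{KK}, and Hubery established a suitably modified statement for affine quivers \cite{Hub}. Polynomiality allows one to treat $q$ as a variable. In particular, it gives a meaning to the limit $q \to 1$, in which the Hall algebra becomes an enveloping algebra and Hall numbers become Euler characteristics \cite{Rin92}, \cite{Rie}.

A duality on the category of $\Lambda$-modules gives rise to orthogonal, symplectic or unitary modules. Young showed that these span a module over the Hall algebra \cite{Y16}. Its structure constant $G^N_{U,M}$ is the number of isotropic submodules of $N$ of type $U$ whose reduction is isometric to $M$. In \cite{Y18} he proved a degenerate Green's theorem for Hall modules over $\mathbb{F}_1$ and for constructible Hall modules, and proposed to view these as classical limits from which to learn about Hall modules over $\mathbb{F}_q$. Related compatibility results are now available for cohomological Hall modules \cite{DL} and for sheaves on smooth stacks \cite{BH}. Passing between $\mathbb{F}_q$ and the classical limit, however, requires polynomiality of $G^N_{U,M}$. To our knowledge, this has been established only in special families, such as modules over a discrete valuation ring with an alternating or Hermitian pairing \cite{SVP}, or nilpotent orbits of classical Lie algebras, through generalized Green functions \cite{Lus}. It is not a formal consequence of the polynomiality of $F^W_{U,V}$, since isotropy is a quadratic condition. Indeed, for the Kronecker quiver, which is covered by Hubery's theorem, $G^N_{U,M}$ can be the number of points of an elliptic curve.

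In this paper, we prove that Hall modules have Hall polynomials throughout finite representation type. Let $\Lambda$ be a representation-finite algebra over $\mathbb{F}_q$, with $q$ odd, and fix any linear duality on its module category. Theorem \ref{thm:main}, our main result, provides polynomials $g_{\pm} \in \Zh[t]$ such that
\[
G^{N_K}_{U_K,M_K} = g_{(-1)^n}(q^n)
\]
for every extension $K = \mathbb{F}_{q^n}$ over which the indecomposable modules remain indecomposable. We make no assumption on the global dimension or on the shape of the Auslander--Reiten quiver, and we allow finite rings of mixed characteristic. The polynomials are computed by an explicit recursion, Theorem \ref{thm:recursion}. Both the denominator $2$ and the dependence on the parity of $n$ are unavoidable, and we give examples showing that the theorem extends neither to characteristic two nor to tame algebras. The special case in which the duality exchanges the factors of $\Lambda \times \Lambda^{\mathrm{op}}$ is Ringel's statement for odd $q$. We use this case, in which there are no self-dual indecomposables, to define the generic Hall algebra.

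We then make Young's proposal precise in finite type. The generic Hall module specializes at $t=1$ to a module which obeys the degenerate Green's theorem (Theorem \ref{thm:green}). We prove that every module obeying that theorem is induced from its coinvariants (Theorem \ref{thm:induced}). This determines the classical limit, as well as the degenerate Hall modules of \cite{Y18} for arbitrary quivers, and yields a Poincar\'e--Birkhoff--Witt basis of the generic Hall module.

To prove the main theorem we regard an isotropic submodule $U \subset N$ as a self-dual monad $U \to N \to PU$. Monads up to homotopy form an abelian category with duality in which almost split sequences are simple objects. Isotropic reduction along these objects does not change the cohomology $M$ of the monad. The obstruction to reversing such a reduction is quadratic, but it turns out to be the given form on $N$ modulo the radical, so its zeros can be counted by the geometry of finite classical groups. The ingredients are Auslander's functor category \cite{ARS}, tilting \cite{HRS}, the theory of forms of Quebbemann, Scharlau and Schulte \cite{QSS}, and blended extensions \cite{SGA7}, \cite{Ber}. Adding simple objects one layer at a time is an idea familiar from Hilbert schemes of surfaces and quiver varieties \cite{ES}, \cite{Nak}. In the absence of a duality, the closest result is Mozgovoy's theorem that translation quiver varieties have Tate motivic classes \cite{Moz}, whose proof is different.

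\section{Symmetric forms over finite rings}

Throughout, $k$ is a finite field of odd cardinality $q$ and $\fo$ is its ring of Witt vectors. Categories and functors are $\fo$-linear and morphism sets are finite, so that $2$ is invertible. We fix an $\fo$-algebra $\Lambda$ with finitely many elements and assume that the category $\cA$ of finite $\Lambda$-modules has finitely many indecomposables up to isomorphism. A reader interested only in $k$-algebras may replace $\fo$ by $k$.

\subsection{Hall modules}

A duality on a category $\cB$ is a functor $P: \cB^{\mathrm{op}} \to \cB$ with an isomorphism $\Theta: \mathrm{id} \Rightarrow P^2$ satisfying $P(\Theta_X) \circ \Theta_{PX} = \mathrm{id}$. We use $\Theta$ to identify $P^2$ with the identity. Then $\beta \mapsto P\beta$ is an involution of $\Hom(X,PX)$, whose $+1$ and $-1$ eigenspaces we denote by $\Sym(X)$ and $\Alt(X)$.

A \emph{form} is an object $N$ with an invertible $\psi \in \Sym(N)$. We write $\simeq_P$ for isometry, $\Aut_P(N)$ for the isometry group, $\perp$ for orthogonal sum, $cN$ for $(N,c\psi)$ and $H(X)$ for the hyperbolic form on $X \oplus PX$. A morphism $f: X \to N$ is isotropic if $Pf \circ \psi \circ f = 0$.

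If $\cB$ is abelian, then $P$ is exact, and an isotropic subobject $U \subset N$ has a reduction $N \git U = U^{\perp}/U$, which is again a form \cite[\S 5]{QSS}. We put
\begin{align*}
F^W_{U,V} &= \# \{ \widetilde{U} \subset W \mid \widetilde{U} \simeq U, \; W/\widetilde{U} \simeq V \}, \\
G^N_{U,M} &= \# \{ \widetilde{U} \subset N \text{ isotropic} \mid \widetilde{U} \simeq U, \; N \git \widetilde{U} \simeq_P M \}.
\end{align*}

Fix a duality on $\cA$. The rules $[U]\cdot[V] = \sum_W F^W_{U,V}[W]$ and $[U] \star [M] = \sum_N G^N_{U,M}[N]$ define the Hall algebra of $\cA$ and the Hall module over it \cite{Y16}.

\begin{Ex}
The following fall within this setting: orthogonal, symplectic and unitary representations of a quiver with involution, bound by relations of finite type; finite abelian $p$-groups of bounded exponent with a symmetric or alternating pairing; and modular representations, with an invariant bilinear form, of a finite group with cyclic Sylow $p$-subgroups. Here $p$ is the characteristic of $k$.
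\end{Ex}

\subsection{Reduction modulo the radical}

Let $\cB$ be a Krull--Schmidt category with duality. Its quotient $\overline{\cB}$ by the radical is a semisimple abelian category with duality. Images in $\overline{\cB}$ are denoted by a bar, and $\bHom = \Hom/\rad$. For an indecomposable $Y$, the ring $D_Y = \bHom(Y,Y)$ is a finite field extension of $k$.

A form in $\overline{\cB}$ amounts to a family of classical structures on its multiplicity spaces. A pair $Y \not\simeq PY$ contributes a vector space and its dual. An indecomposable $Y \simeq PY$ contributes a non-degenerate symmetric, alternating or Hermitian form over $D_Y$. The kind depends only on $Y$, which is accordingly called orthogonal, symplectic or unitary \cite[\S 3]{QSS}.

We will twice use the following facts about a nilpotent ideal $J$ which is stable under an anti-involution $*$.
\begin{enumerate}[label=(\alph*)]
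\item If $r = r^* \in J$, then the binomial series defines a self-adjoint element $(1+r)^{-1/2}$ of $1+J$. Hence, if $f$ is an isomorphism between forms with $f^*f \in 1+J$, then $f(f^*f)^{-1/2}$ is an isometry.
\item The map $x \mapsto (1+x)(1-x)^{-1}$ is a bijection from $\{x \in J \mid x^* = -x\}$ to $\{u \in 1+J \mid u^*u = 1\}$.
\end{enumerate}

\begin{Lem}[{\cite{QSS}}]
\label{lem:radical}
The assignment $N \mapsto \overline{N}$ is a bijection on isometry classes. In particular, Witt cancellation holds in $\cB$. Moreover,
\[
|\Aut_P(N)| = |\Aut_P(\overline{N})| \cdot |\Alt(N) \cap \rad(N,PN)|.
\]
\end{Lem}

\begin{proof}
A form in $\overline{\cB}$ is lifted by symmetrizing any lift of $\overline{\psi}$, and isometries lift by (a). The kernel of $\Aut_P(N) \to \Aut_P(\overline{N})$ is counted by (b), since $x^* = -x$ if and only if $\psi x \in \Alt(N)$.
\end{proof}

Let $GW$ be the group completion of the monoid of isometry classes of forms in $\cA$ under $\perp$. By Witt cancellation, a form is determined by its class in $GW$.

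\subsection{Extension of scalars}
\label{sec:scalars}

A finite extension $K$ of $k$ is called \emph{conservative} if $D_Y \otimes_k K$ is a field for every indecomposable $Y \in \cA$, that is, if $[K:k]$ is prime to every $[D_Y:k]$. Let $\fo_K$ be the Witt vectors of $K$, and regard $K^{\times}$ as a subgroup of $\fo_K^{\times}$.

Let $\cB$ be a Krull--Schmidt category with duality whose residue fields are among these $D_Y$. Tensoring its morphism groups with $\fo_K$ gives a Krull--Schmidt category with duality $\cB_K$. It has the same indecomposables as $\cB$, and its radical is obtained from that of $\cB$ by extension of scalars. Since $\fo_K$ is \'etale over $\fo$, every finite module over $\Lambda_K = \Lambda \otimes_{\fo} \fo_K$ is a summand of one extended from $\Lambda$. Hence $\cA_K$ is the category of finite $\Lambda_K$-modules. Almost split sequences in $\cA$ remain almost split in $\cA_K$, because the radical is preserved.

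From now on, $\fK$ denotes either the set of conservative extensions of odd degree or, if it is non-empty, the set of those of even degree. In either case $\fK$ is infinite. For $K \in \fK$, put $\varepsilon_K = 1$ in the odd case and let $\varepsilon_K \in K^{\times}$ be a non-square in the even case.

\begin{Lem}
\label{lem:types}
Every form in $\cB_K$ is isometric to $(N_0)_K \perp \varepsilon_K (N_1)_K$ for some forms $N_0, N_1$ in $\cB$. The Witt indices of the multiplicity spaces of this form do not depend on $K \in \fK$. Neither does the condition that two pairs $(N_0,N_1)$ define isometric forms.
\end{Lem}

\begin{proof}
By Lemma \ref{lem:radical} we may work with multiplicity spaces. Alternating and Hermitian forms over a finite field are classified by their rank, and symmetric forms by their rank and discriminant. An extension of odd degree induces a bijection on square classes and preserves the kind of each $Y$. This settles the odd case.

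In the even case every $[D_Y:k]$ is odd. Hence no $Y$ is unitary, and $\varepsilon_K$ remains a non-square in $D_Y \otimes_k K$, while all elements of $D_Y$, including $-1$, become squares. The discriminant at an orthogonal $Y$ is therefore given by the parity of the multiplicity of $Y$ in $N_1$, and the assertions follow.
\end{proof}

We use Lemma \ref{lem:types} to identify the sets of isometry classes in the categories $\cB_K$, $K \in \fK$, and call the elements of the resulting set \emph{types}. The identification respects orthogonal sums and hyperbolic forms, so it also identifies the groups $GW$. Every form over $k$ determines a type. In the odd case, types are the same as isometry classes over $k$.

\begin{Def}
Let $R \subset \mathbb{Q}(t)$ be the ring generated by $\frac12$, $t^{\pm 1}$ and $(t^a-1)^{-1}$, $a \geq 1$. A function on $\fK$ is uniform if it is of the form $K \mapsto \phi(|K|)$ for some $\phi \in R$.
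\end{Def}

\begin{Lem}
\label{lem:uniform}
Let $X, X'$ be objects of $\cB$ and let $N$ be a type. The following quantities, computed in $\cB_K$, are uniform:
\begin{enumerate}
\item the orders of $\Hom(X,X')$, $\bHom(X,X')$, $\Sym(X)$, $\Alt(X)$, $\Aut(X)$ and $\Aut_P(N)$, and their inverses;
\item the number of isotropic morphisms $\overline{X} \to \overline{N}$;
\item the number of subobjects of $\overline{X}{}' \oplus \overline{N}$ which are isomorphic to $\overline{X}$ and have isotropic image in $\overline{N}$.
\end{enumerate}
\end{Lem}

\begin{proof}
An $\fo$-module of length $a$ has $|K|^a$ elements after extension of scalars. The order of a finite general linear, orthogonal, symplectic or unitary group is a product of factors $2$, $t$ and $t^a \pm 1$, where $t = |K|$, and these factors are determined by the rank and Witt index. Statement (i) now follows from Lemmas \ref{lem:radical} and \ref{lem:types}.

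The number of totally isotropic subspaces of given dimension in a classical space is a polynomial determined by its kind, rank and Witt index. The same is true of the number of mutually orthogonal pairs of subspaces, of given dimensions, in a vector space and its dual. Hence the number of isotropic subobjects of $\overline{N}$ in a given isomorphism class is uniform. For (ii) and (iii), sort by the image in $\overline{N}$. It then remains to count surjective linear maps, or subspaces of a direct sum which project onto one summand, and these counts are polynomial.
\end{proof}

\section{The category of monads}
\label{sec:monads}

In this section the ground field is fixed. The results will later be applied to each $\cA_K$.

\subsection{Monads and almost split sequences}

Let $\cD = K^b(\cA)$ be the homotopy category of bounded complexes of modules. We stress that quasi-isomorphisms are not inverted. A complex is minimal if its differentials are radical. Every complex is the direct sum of a minimal complex and a contractible one, and a homotopy equivalence between minimal complexes is an isomorphism.

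\begin{Def}
A monad is a complex $C = (C^{-1} \xrightarrow{i} C^0 \xrightarrow{p} C^1)$ in which $i$ is injective and $p$ is surjective. Its cohomology is $\bh(C) = \ker p/ \operatorname{im} i$. We denote by $\cC \subset \cD$ the full subcategory of objects isomorphic to monads.
\end{Def}

Let $\operatorname{mod} \cA$ be the category of contravariant functors from $\cA$ to finite $\fo$-modules. It is the module category of the Auslander algebra, and so has global dimension at most two \cite[\S VI.5]{ARS}. Its projective objects are the functors $\widehat{X} = \Hom(-,X)$, whence $\cD \simeq D^b(\operatorname{mod} \cA)$. Let $\cF \subset \operatorname{mod} \cA$ be the Serre subcategory of functors which vanish on $\Lambda$.

\begin{Lem}
\label{lem:heart}
The category $\cC$ is the heart of a bounded $t$-structure on $\cD$. The functor $\bh: \cC \to \cA$ is exact, with kernel $\cF[-1]$.
\end{Lem}

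\begin{proof}
The subcategory $\cF$ is a torsion class. Representable functors are torsion-free, since a non-zero map of modules is non-zero on some element. For any functor $F$, the natural map $F \to \widehat{F(\Lambda)}$ is bijective at $\Lambda$, so its kernel lies in $\cF$. The torsion-free functors are therefore the subfunctors of representable functors, and they have projective dimension at most one. By \cite[Proposition I.2.1]{HRS}, the complexes whose cohomology is torsion-free in degree $0$, torsion in degree $1$ and zero otherwise form a heart $\cC'$.

If $C$ is a monad, then $H^{-1}(\widehat{C}) = 0$, $H^0(\widehat{C}) \subset \widehat{\bh(C)}$ and $H^1(\widehat{C}) \in \cF$. Hence $\cC \subset \cC'$. Conversely, the bounds on projective dimension show that an object of $\cC'$ is represented by a complex of modules in degrees $-1,0,1$. Evaluating its cohomology functors at $\Lambda$ shows that this complex is a monad. Exactness of $\bh$ follows from the long exact cohomology sequence, and its kernel is $\cF[-1]$ by the inclusion $H^0(\widehat{C}) \subset \widehat{\bh(C)}$.
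\end{proof}

In particular, $\cC$ is abelian and $\Ext^1_{\cC}(C,C') = \Hom_{\cD}(C,C'[1])$. For a module $A$ without injective summands, let
\[
\Sigma_A = (A \to E_A \to \tau^{-1}A)
\]
be the direct sum of the almost split sequences starting at the indecomposable summands of $A$. This is a minimal monad, and $\widehat{\Sigma}_A$ is a projective resolution of $\bHom(-,\tau^{-1}A)[-1]$. For indecomposable $A$, the $\Sigma_A$ are thus the simple objects of the Serre subcategory $\cF[-1] \subset \cC$, and $\End_{\cC}(\Sigma_A) \simeq D_{\tau^{-1}A} \simeq D_A$.

Let $\cS \subset \cC$ be the semisimple category formed by the objects $\Sigma_A$. We write $\soc C$ for the largest subobject of $C$ which lies in $\cS$.

Extend $P$ to complexes by $(PC)^j = P(C^{-j})$, with differentials $P(d)$. This duality preserves monads and almost split sequences. It therefore induces dualities on $\cC$ and $\cS$, and it commutes with $\bh$.

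\begin{Lem}
\label{lem:hom}
Let $C$ be a minimal monad.
\begin{enumerate}
\item Taking the component in degree $1-j$ defines an isomorphism
\[
\Hom_{\cD}(C,\Sigma_A[j]) \simeq \bHom(C^{1-j},\tau^{-1}A).
\]
\item The module $C^{-1}$ has no injective summand, and $\soc C \simeq \Sigma_{C^{-1}}$.
\end{enumerate}
\end{Lem}

\begin{proof}
The groups in (i) are the cohomology groups of the complex $\bHom(C^{\bullet},\tau^{-1}A)$, whose differentials vanish by minimality. An injective summand of $C^{-1}$ would be a summand of $C^0$ via $i$, contrary to minimality. Finally, (i) gives
\[
\Hom_{\cC}(\Sigma_A,C) \simeq \Hom_{\cC}(PC,P\Sigma_A) \simeq \bHom(PC^{-1},PA) \simeq \bHom(A,C^{-1}).
\]
Taking $A$ to be indecomposable determines the multiplicities in $\soc C$.
\end{proof}

Let $\lambda(X)$ be the length over $\fo$ of $\bigoplus_Y \Hom(Y,X)$, where $Y$ runs over the indecomposables of $\cA$. For a monad $C$, put
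\[
\ell(C) = \lambda(\bh(C)) + \lambda(C^{-1}) - \lambda(C^0) + \lambda(C^1).
\]
Left exactness of $\Hom$ gives $\ell(C) \geq 0$. We have $\ell(\Sigma_A) > 0$ for $A \neq 0$. If $\Sigma \in \cS$ is a subobject of $C$, then $\bh(C/\Sigma) \simeq \bh(C)$, and so $\ell(C) = \ell(\Sigma) + \ell(C/\Sigma)$. In particular,
\begin{equation}
\label{eq:bound}
\ell(\soc C) \leq \ell(C).
\end{equation}

\subsection{Symmetric monads}

An isotropic submodule $i: U \hookrightarrow N$ of a form $(N,\psi)$ defines a monad
\[
C(U \subset N) = \big( U \xrightarrow{\;i\;} N \xrightarrow{\;i^{\dagger}\;} PU \big), \qquad i^{\dagger} = Pi \circ \psi.
\]
It carries the form $(1,\psi,1)$, and its cohomology is the form $N \git U$. It is minimal precisely when $i$ is radical, in which case we call $U \subset N$ a \emph{minimal pair}. An isometry of pairs is an isometry of forms which matches the submodules.

\begin{Lem}
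\label{lem:pairs}
The assignment $(U \subset N) \mapsto C = C(U \subset N)$ is a bijection from isometry classes of minimal pairs to isometry classes of forms in $\cC$. Moreover,
\[
|\Aut_P(U \subset N)| = |\Aut_P(C)| \cdot \frac{|\Hom(N,U)|}{|\Sym(PU)|}.
\]
\end{Lem}

\begin{proof}
Represent a form in $\cC$ by a minimal monad $C$ and a chain map $\Psi: C \to PC$. After replacing $\Psi$ by $\frac12(\Psi + P\Psi)$, it is symmetric as a chain map. It is invertible by minimality. Using $\Psi^1$ to identify $C^1$ with $PC^{-1}$, we find that $C$ comes from a minimal pair.

Isometries of pairs are the same as strict isometries of the associated complexes. The null-homotopic endomorphisms of $C$ have radical components, so they form a nilpotent ideal $J$. By (a), every isometry in $\cC$ between minimal monads is homotopic to a strict one. This proves the first claim. It also shows that $\Aut_P(U \subset N) \to \Aut_P(C)$ is surjective, and by (b) the kernel is in bijection with $J^- = \{x \in J \mid x^* = -x\}$.

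An endomorphism of a monad is determined by its component in degree zero. For $h: N \to U$, write $h^{\dagger} = \psi^{-1} \circ Ph$. Then $J$ consists of the maps $ih_1 + h_2^{\dagger} i^{\dagger}$, and $(ih)^* = h^{\dagger} i^{\dagger}$. Hence $h \mapsto ih - h^{\dagger}i^{\dagger}$ maps $\Hom(N,U)$ onto $J^-$. An element $h$ of the kernel vanishes on $\ker i^{\dagger}$, so $h = g i^{\dagger}$ for a unique $g: PU \to U$. The condition $ih = h^{\dagger}i^{\dagger}$ then reads $g = Pg$. The kernel is thus $\Sym(PU)$.
\end{proof}

For a form $C$ in $\cC$ with minimal pair $U \subset N$, define
\[
w(C) = [N] - [H(U)] \in GW.
\]
This invariant is additive under $\perp$. Extending $\lambda$ additively to $GW$, we have $\ell(C) = \lambda(\bh(C)) - \lambda(w(C))$.

\begin{Lem}
\label{lem:invariants}
Let $\Sigma \in \cS$ be an isotropic subobject of a form $C$ in $\cC$, and let $C' = C \git \Sigma$. Then
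\[
\bh(C) \simeq_P \bh(C'), \qquad w(C) = w(C') + w(H(\Sigma)).
\]
\end{Lem}

\begin{proof}
Put $B = \Sigma^{\perp}$. The forms on $C$ and $C'$ have the same pullback to $B$. Since $\bh$ is exact and kills $\Sigma$ and $P\Sigma$, the maps $\bh(C) \leftarrow \bh(B) \to \bh(C')$ are isomorphisms. This proves the first claim.

The diagonal map $u: B \to C'' = C \perp (-C')$ is a Lagrangian. That is, if $\Psi$ denotes the form on $C''$, then
\[
0 \to B \xrightarrow{\;u\;} C'' \xrightarrow{Pu \circ \Psi} PB \to 0
\]
is exact. Consider the functor $\Phi: \cD \to \overline{\cA}$ which reduces a complex modulo the radical and then takes cohomology in degree zero. It is cohomological and commutes with $P$. The image of $\Phi(u)$ is therefore a Lagrangian in $\Phi(C'') = \overline{N} \perp (-\overline{N}{}')$, where $N$ and $N'$ are the middle terms of the minimal models of $C$ and $C'$. As $\overline{\cA}$ is semisimple, this form is hyperbolic, and so is $N \perp (-N')$ by Lemma \ref{lem:radical}. Since $N' \perp (-N')$ is also hyperbolic, we obtain
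\[
w(C) - w(C') - w(H(\Sigma)) = [H(X_1)] - [H(X_2)]
\]
for some modules $X_1, X_2$.

The image of $w(C)$ in the split Grothendieck group of $\cA$ is $\sum_j (-1)^j [C^j]$, which is additive on exact triangles. Hence $X_1 \oplus PX_1 \simeq X_2 \oplus PX_2$. Since $H(Y) \simeq_P H(PY)$ for each indecomposable $Y$, this implies $H(X_1) \simeq_P H(X_2)$.
\end{proof}

\subsection{Symmetric extensions by almost split sequences}

We now count the ways to reverse an isotropic reduction. For hereditary categories such a count appears in \cite{Y16}. The category $\cC$ is not hereditary, and there is an obstruction to take into account.

Let $\Sigma = \Sigma_A$. Dualizing short exact sequences defines a linear involution of $\Ext^1_{\cC}(P\Sigma,\Sigma)$, whose fixed subgroup we denote by $\Ext^1_{\cC}(P\Sigma,\Sigma)^+$. Put
\[
c(A) = \frac{|\Ext^1_{\cC}(P\Sigma,\Sigma)^+|}{|\Aut(\Sigma)| \, |\Alt(P\Sigma)|}.
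\]
For a form $N'$ in $\cA$, let $z(A,N')$ be the number of isotropic morphisms $\overline{P\tau^{-1}A} \to \overline{N}{}'$.

\begin{Lem}
\label{lem:extensions}
Let $C'$ be a form in $\cC$ with minimal pair $U' \subset N'$. Then
\[
\sum_C \frac{G^C_{\Sigma_A,C'}}{|\Aut_P(C)|} = \frac{c(A) \, z(A,N')}{|\bHom(PU',\tau^{-1}A)| \, |\Aut_P(C')|},
\]
where $C$ runs over the isometry classes of forms in $\cC$.
\end{Lem}

\begin{proof}
Recall that the cardinality of a groupoid is the sum of $|\Aut|^{-1}$ over its isomorphism classes. Multiplied by $|\Aut(\Sigma)| \, |\Aut_P(C')|$, the left hand side is the cardinality of the groupoid of forms $C$ equipped with an isotropic monomorphism $\Sigma \to C$ and an isometry $C \git \Sigma \to C'$. Taking $B = \Sigma^{\perp}$ maps this groupoid to the groupoid of extensions
\[
0 \to \Sigma \xrightarrow{\;j\;} B \xrightarrow{\;\pi\;} C' \to 0.
\]
By Lemma \ref{lem:hom}, each such extension has $|\Hom_{\cC}(C',\Sigma)| = |\bHom(PU',\tau^{-1}A)|$ automorphisms. It therefore suffices to show that the fibre is non-empty over exactly $z(A,N')$ extension classes, and that it then has cardinality $|\Ext^1_{\cC}(P\Sigma,\Sigma)^+|/|\Alt(P\Sigma)|$.

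Fix an extension, with class $\xi \in \Ext^1_{\cC}(C',\Sigma)$. Let $\Psi'$ be the form on $C'$ and use it to regard the class of the dual extension as an element $\xi^{\dagger} \in \Ext^1_{\cC}(P\Sigma,C')$. A blended extension is a diagram $B \xrightarrow{u} X \xrightarrow{v} PB$ such that $vu = P\pi \circ \Psi' \circ \pi$ and the sequences
\[
0 \to B \xrightarrow{\;u\;} X \xrightarrow{Pj \circ v} P\Sigma \to 0, \qquad 0 \to \Sigma \xrightarrow{\;uj\;} X \xrightarrow{\;v\;} PB \to 0
\]
are exact. We use the following facts from \cite[\S 9.3]{SGA7}.
\begin{itemize}
\item A blended extension exists if and only if $\xi^{\dagger}$ lifts to $\Ext^1_{\cC}(P\Sigma,B)$. In our setting, this means that $\xi[1] \circ \xi^{\dagger} = 0$ in $\Hom_{\cD}(P\Sigma,\Sigma[2])$.
\item In that case, the isomorphism classes of blended extensions form a torsor for $\Ext^1_{\cC}(P\Sigma,\Sigma)$ under Baer sum.
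\item The automorphisms of a blended extension are the maps $1 + uj \circ y \circ Pj \circ v$ with $y \in \Hom_{\cC}(P\Sigma,\Sigma)$.
\end{itemize}

The duality acts on blended extensions by $(X,u,v) \mapsto (PX,Pv,Pu)$; compare \cite{Ber}. The fibre over our extension is the groupoid of blended extensions $X$ equipped with an isomorphism of blended extensions $\Psi: X \to PX$ such that $P\Psi = \Psi$. Suppose that $\xi[1] \circ \xi^{\dagger} = 0$. Since $P$ respects Baer sums, it acts on the torsor of isomorphism classes by an affine involution. The torsor has odd order, so this involution has a fixed point, and hence exactly $|\Ext^1_{\cC}(P\Sigma,\Sigma)^+|$ fixed points.

For a fixed class $X$, the isomorphisms $X \to PX$ are the maps $\Psi + Pv \circ j \circ y \circ Pj \circ v$, where $\Psi$ is any one of them. The involution $P$ acts on this set affinely, with linear part $y \mapsto Py$. So $|\Sym(P\Sigma)|$ of these isomorphisms are symmetric. Dividing by the number $|\Hom_{\cC}(P\Sigma,\Sigma)|$ of automorphisms, we see that $X$ contributes $|\Alt(P\Sigma)|^{-1}$ to the cardinality of the fibre, as required.

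It remains to compute the obstruction. By Lemma \ref{lem:hom}, the class $\xi$ is a chain map $C' \to \Sigma[1]$, and corresponds bijectively to the class modulo the radical of its degree zero component $\eta: N' \to \tau^{-1}A$. The extension is represented by $\Sigma \oplus C'$ with differential twisted by this chain map. Dualizing, we see that the component of $\xi^{\dagger}: P\Sigma \to C'[1]$ in degree $-1$ is
\[
\pm \psi'^{-1} \circ P\eta: P\tau^{-1}A \to N',
\]
where $\psi'$ is the form on $N'$. The component of $\xi[1] \circ \xi^{\dagger}$ in degree $-1$ is therefore $\pm \eta \circ \psi'^{-1} \circ P\eta$. Apply Lemma \ref{lem:hom} to the minimal monad $P\Sigma$, with $j=2$. It shows that the obstruction vanishes if and only if this component is radical, that is, if and only if $\psi'^{-1} \circ P\eta$ is isotropic in $\overline{\cA}$. There are $z(A,N')$ such classes $\xi$.
\end{proof}

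\section{The generic case}

\subsection{A recursion for the structure constants}

Fix a form $M$ in $\cA$. For $\gamma \in GW$ and a module $U$ without injective summands, put
\[
\mu(\gamma,U) = \sum_C \frac{1}{|\Aut_P(C)|},
\]
where $C$ runs over the isometry classes of forms in $\cC$ such that
\[
\bh(C) \simeq_P M, \qquad w(C) = \gamma, \qquad \soc C \simeq \Sigma_U.
\]
By Lemmas \ref{lem:hom} and \ref{lem:pairs}, these forms correspond to minimal pairs $U \subset N$ with $[N] = \gamma + [H(U)]$ and reduction $M$. In particular, the sum is finite. We set $\mu(\gamma,U) = 0$ if $U$ has an injective summand. Let $\nu(\gamma,U)$ be the part of the sum over those $C$ for which $\soc C$ is isotropic.

\begin{Lem}
\label{lem:Gmu}
Let $N$ be a form, $U$ a module and $\gamma = [N] - [H(U)]$. Then
\[
G^N_{U,M} = |\Aut_P(N)| \sum_{\substack{X \oplus U_0 \simeq U \\ H(X) \perp N_0 \simeq_P N}} \frac{|\Sym(PU_0)| \; \mu(\gamma,U_0)}{|\Aut(X)| \, |\Alt(PX)| \, |\Hom(X,U_0)| \, |\Hom(N_0,U)|},
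\]
where the sum is over isomorphism classes of $X, U_0$ and isometry classes of $N_0$.
\end{Lem}

\begin{proof}
Let $i: \widetilde{U} \hookrightarrow N$ be counted by $G^N_{U,M}$. Define $X$ by $\overline{X} \simeq \operatorname{im} \overline{i}$, and write $U \simeq X \oplus U_0$. Consider the submodules $\widetilde{X} \subset \widetilde{U}$ which are direct summands of $N$ and are isomorphic to $X$. They are the images of the maps $X \to \widetilde{U}$ which become isomorphisms onto $\operatorname{im} \overline{i}$ in $\overline{\cA}$. There are $|\Aut(X)| \, |\Hom(X,U_0)|$ such maps, and hence $|\Hom(X,U_0)|$ such submodules.

An isotropic direct summand $\widetilde{X}$ of $N$ is the standard Lagrangian in a decomposition $N = H(\widetilde{X}) \perp N_0$, because $2$ is invertible. By Witt cancellation, those isomorphic to $X$ form a single orbit of $\Aut_P(N)$. The stabilizer maps onto $\Aut(X) \times \Aut_P(N_0)$. The kernel consists of unipotent block matrices, with an arbitrary entry in $\Hom(N_0,X)$ and an entry in $\Hom(PX,X)$ whose symmetric part is prescribed. The orbit thus has cardinality
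\[
\frac{|\Aut_P(N)|}{|\Aut(X)| \, |\Aut_P(N_0)| \, |\Hom(N_0,X)| \, |\Alt(PX)|}.
\]

An isotropic submodule containing $\widetilde{X}$ is of the form $\widetilde{X} \oplus \widetilde{U}_0$ with $\widetilde{U}_0 \subset N_0$ isotropic, and its reduction is $N_0 \git \widetilde{U}_0$. Its image in $\overline{N}$ is isomorphic to $\overline{X}$ if and only if $\widetilde{U}_0 \subset N_0$ is a minimal pair. By Lemma \ref{lem:pairs} and the orbit-stabilizer theorem, the number of such $\widetilde{U}_0$ of type $U_0$ with reduction $M$ is
\[
|\Aut_P(N_0)| \, \frac{|\Sym(PU_0)|}{|\Hom(N_0,U_0)|} \, \mu(\gamma,U_0).
\]
Counting the pairs $\widetilde{X} \subset \widetilde{U}$ in two ways gives the formula.
\end{proof}

Below, $T$ runs over the isometry classes of forms in $\cS$, and $A,U,V$ over the isomorphism classes of modules without injective summands. Let $\iota(A;V,T)$ be the number of subobjects of $\Sigma_V \oplus T$ which are isomorphic to $\Sigma_A$ and have isotropic image in $T$.

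\begin{Thm}
\label{thm:recursion}
The following identities hold for all $\gamma \in GW$.
\begin{enumerate}
\item We have $\nu(\gamma,0) = |\Aut_P(M)|^{-1}$ if $\gamma = [M]$, and $\nu(\gamma,0) = 0$ otherwise.
\item For each $U$,
\[
\mu(\gamma,U) = \sum_{\Sigma_V \oplus T \simeq \Sigma_U} \frac{\nu(\gamma - w(T),V)}{|\Aut_P(T)| \, |\Hom_{\cC}(T,\Sigma_V)|}.
\]
\item For each $A$, writing $\gamma_A = \gamma - w(H(\Sigma_A))$,
\[
\sum_{V,T} \frac{\iota(A;V,T) \, \nu(\gamma - w(T),V)}{|\Aut_P(T)| \, |\Hom_{\cC}(T,\Sigma_V)|}
= c(A) \sum_{\substack{U,N' \\ [N'] = \gamma_A + [H(U)]}} \frac{z(A,N') \, \mu(\gamma_A,U)}{|\bHom(PU,\tau^{-1}A)|}.
\]
\end{enumerate}
\end{Thm}

\begin{proof}
A minimal pair with $U = 0$ is just a form in $\cA$, which gives (i).

Let $C$ be a form in $\cC$, and let $\Sigma_V$ be the radical of the restriction of the form to $\soc C$. This radical has $|\Hom_{\cC}(T,\Sigma_V)|$ complements $T$ in $\soc C$, each of which is non-degenerate. For any one of them we have $C = T \perp C_0$, and $\soc C_0 = \Sigma_V$ is isotropic. Conversely, if $T$ is a form in $\cS$ and $C_0$ has isotropic socle, then $T$ is such a complement in $T \perp C_0$. The groupoid of forms $C$ with a chosen complement is therefore equivalent to the groupoid of pairs $(T,C_0)$. Since $\bh(C) = \bh(C_0)$ and $w(C) = w(T) + w(C_0)$, we obtain (ii).

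For (iii), we compute the cardinality of the groupoid of forms $C$, with $\bh(C) \simeq_P M$ and $w(C) = \gamma$, equipped with an isotropic subobject isomorphic to $\Sigma_A$. Such a subobject lies in $\soc C = \Sigma_V \oplus T$, so there are $\iota(A;V,T)$ of them. The argument for (ii) then gives the left hand side. Alternatively, we can sort by the reduction $C'$. By Lemma \ref{lem:invariants}, the conditions on $C$ are equivalent to $\bh(C') \simeq_P M$ and $w(C') = \gamma_A$. Summing Lemma \ref{lem:extensions} over these $C'$ gives the right hand side.
\end{proof}

\subsection{Existence of Hall polynomials}

We can now prove the main result. Recall from Section \ref{sec:scalars} that $\fK$ is the set of conservative extensions of $k$ whose degree has a given parity.

\begin{Thm}
\label{thm:main}
Let $\Lambda$ be a representation-finite finite $\fo$-algebra, and fix a duality on its category of finite modules. For every module $U$ and all types $M,N$, there is a unique polynomial $g^N_{U,M} \in \Zh[t]$ such that
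\[
G^{N_K}_{U_K,M_K} = g^N_{U,M}(|K|) \qquad \text{for all } K \in \fK.
\]
\end{Thm}

\begin{proof}
Apply Theorem \ref{thm:recursion} to each $\cA_K$. We first check that the identities so obtained have the same shape for all $K \in \fK$.

The category $\cS$ attached to $\cA_K$ is $\cS_K$, so Lemmas \ref{lem:types} and \ref{lem:uniform} apply to both $\cA$ and $\cS$. The index sets of the sums are therefore independent of $K$. A type in $\cS$ is represented by $(T_0)_K \perp \varepsilon_K (T_1)_K$. Its minimal pair is obtained in the same way from those of $T_0$ and $T_1$, so its invariant $w$ is independent of $K$. The function $\lambda$, computed with lengths over $\fo_K$, is also independent of $K$. The group $\Ext^1_{\cC}(P\Sigma_A,\Sigma_A)$ and its involution are compatible with extension of scalars. Together with Lemma \ref{lem:uniform}, this shows that all coefficients in Theorem \ref{thm:recursion} and Lemma \ref{lem:Gmu} are uniform.

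Put $\ell(\gamma) = \lambda(M) - \lambda(\gamma)$. This is the value of $\ell$ on every form counted by $\mu(\gamma,U)$. By \eqref{eq:bound}, both $\mu(\gamma,U)$ and $\nu(\gamma,U)$ vanish unless $\ell(\Sigma_U) \leq \ell(\gamma)$. For given $\gamma$, this confines $U$ to a finite set which does not depend on $K$. In the same way, all sums in Theorem \ref{thm:recursion} can be restricted to finite sets which do not depend on $K$.

We prove by induction on $\ell(\gamma)$ that $\mu(\gamma,U)$ and $\nu(\gamma,U)$ are uniform. They vanish when $\ell(\gamma) < 0$. For the inductive step, let $A \neq 0$ and consider Theorem \ref{thm:recursion}(iii). We have $\ell(\gamma_A) < \ell(\gamma)$, and $\ell(\gamma - w(T)) < \ell(\gamma)$ whenever $T \neq 0$. By induction, all terms are uniform except possibly those on the left with $T = 0$. Hence
\[
\sum_V \iota(A;V,0) \, \nu(\gamma,V)
\]
is uniform. Now $\iota(A;V,0)$ vanishes unless $A$ is a summand of $V$, and $\iota(A;A,0) = 1$. Descending induction on the number of summands of $A$ shows that $\nu(\gamma,A)$ is uniform for every $A \neq 0$. The case $A = 0$ is Theorem \ref{thm:recursion}(i). Theorem \ref{thm:recursion}(ii) then shows that $\mu(\gamma,U)$ is uniform, which completes the induction.

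By Lemma \ref{lem:Gmu}, there is $\phi \in R$ with $G^{N_K}_{U_K,M_K} = \phi(|K|)$ for all $K \in \fK$. Division with remainder gives $\phi = g + r$, where $r(t) \to 0$ as $t \to \infty$. Since $\phi$ has a monic denominator, $g \in \Zh[t]$. The numbers $r(|K|) = \phi(|K|) - g(|K|)$ are rational with bounded denominators, so they vanish for large $K$. As $\fK$ is infinite, $r = 0$ and $g$ is unique.
\end{proof}

\begin{Rem}
The category $\cA \times \cA^{\mathrm{op}}$ is the category of finite modules over $\Lambda \times \Lambda^{\mathrm{op}}$, and exchanging the factors defines a duality on it. For this duality we have $G^{H(W,0)}_{(U,V),0} = F^W_{U,V}$. Theorem \ref{thm:main} therefore also provides polynomials $f^W_{U,V}$ for the Hall algebra. In this case neither the module category nor $\cS$ has a self-dual indecomposable, so the parity of $[K:k]$ plays no role in the proof.
\end{Rem}

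\subsection{Examples}

We first illustrate the recursion, and then show that the form and the hypotheses of Theorem \ref{thm:main} cannot be improved in the obvious ways.

\begin{Ex}
Let $\Lambda = k[x]/(x^2)$, with the $k$-linear duality and symmetric bilinear forms, and let $S$ be the simple module. The only simple object of $\cS$ is $\Sigma_S = (S \to \Lambda \to S)$. It is orthogonal, and $c(S) = (q-1)^{-1}$. Take $M = H(S)$, $N = H(\Lambda)$ and $\gamma = [N] - [H(S)]$. Then $\gamma_S = [M]$ and $z(S,M) = 2q-1$. For $A = S$, the only non-zero terms on the left of Theorem \ref{thm:recursion}(iii) are those with $(V,T) = (S,0)$ and $(0,H(\Sigma_S))$, and the identity reads
\[
\nu(\gamma,S) + \frac{2}{2(q-1) \cdot 2(q-1)} = \frac{1}{q-1} \cdot \frac{2q-1}{2(q-1)}.
\]
Thus $\mu(\gamma,S) = \nu(\gamma,S) = (q-1)^{-1}$. Since $|\Aut_P(N)| = 2q(q-1)$, Lemma \ref{lem:Gmu} gives $G^N_{S,M} = 2$.

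This can be checked directly. The socle of $N$ is identified with a hyperbolic plane, and its two isotropic lines have reduction $H(S)$. The other $q-1$ lines have as reduction one of the two forms on $\Lambda$, each of which occurs $\frac12(q-1)$ times. In particular, the denominator $2$ in Theorem \ref{thm:main} is needed.
\end{Ex}

\begin{Ex}
\begin{enumerate}
\item Let $\Lambda = k$. An anisotropic plane has no isotropic line over extensions of odd degree, and has two over extensions of even degree. The parities must therefore be separated.

\item In characteristic two, the rank one forms $\langle 1 + ax \rangle$, $a \in K$, over $K[x]/(x^2)$ are pairwise non-isometric. The isometry classes over different fields then cannot be identified.

\item Give the Kronecker quiver the duality for which a form is a pair of symmetric maps $b_1,b_2: V \to V^*$. Choose $N$, with $\dim V = 4$, so that the two quadrics meet in an ordinary elliptic curve $E \subset \mathbb{P}^3$. The Lagrangian subrepresentations of dimension vector $(1,3)$ are the pairs $(L,L^{\perp})$ with $L \in E$. Since $E$ is smooth, $b_1(L)$ and $b_2(L)$ are independent. All these subrepresentations are thus isomorphic to the direct sum $U$ of the two indecomposable projectives. It follows that
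\[
G^{N_K}_{U_K,0} = |E(K)|,
\]
which is not a polynomial in $|K|$ on any arithmetic progression of degrees. So Theorem \ref{thm:main} fails for tame hereditary algebras.
\end{enumerate}
\end{Ex}

\section{The classical limit}

\subsection{A degenerate Green's theorem}

Fix $\fK$. The polynomials $f^W_{U,V}$ and $g^N_{U,M}$ define a $\Zh[t]$-algebra $\mathcal{H}(t)$ and an $\mathcal{H}(t)$-module $\mathcal{M}(t)$, with bases the isomorphism classes of modules and the types, respectively. The associativity identities hold because they hold at infinitely many values of $t$. We call $\mathcal{M}(t)$ the generic Hall module.

Let $\sH$ and $\sM$ be the specializations at $t=1$, tensored with $\mathbb{Q}$. The rule $[U] \mapsto [PU]$ defines an anti-involution $P$ of $\sH$. Following \cite[\S 2]{Y18}, define a coproduct and a coaction by
\[
\Delta[W] = \sum_{U \oplus V \simeq W} [U] \otimes [V], \qquad
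\rho[N] = \sum_{H(U) \perp M \simeq_P N} [U] \otimes [M],
\]
and let $\sH^{\otimes 3}$ act on $\sH \otimes \sM$ by
\[
(u_1 \otimes u_2 \otimes u_3) \star_P (a \otimes m) = u_1 \, a \, P(u_2) \otimes u_3 \star m.
\]

\begin{Thm}
\label{thm:green}
The coproduct $\Delta$ makes $\sH$ a cocommutative bialgebra, and
\begin{equation}
\label{eq:green}
(P \otimes \mathrm{id}) \circ \rho = \rho, \qquad \rho(u \star m) = \Delta^2(u) \star_P \rho(m)
\end{equation}
for all $u \in \sH$ and $m \in \sM$.
\end{Thm}

\begin{proof}
The first identity holds because $H(U) \simeq_P H(PU)$. For the second, we use a finite field version of the torus argument of \cite{Rie} and \cite[\S 3.4]{Y18}. The coefficient of $[V] \otimes [L]$ in $\rho([U] \star [M])$ is $g^N_{U,M}(1)$, where $N = H(V) \perp L$. Let $z \in K^{\times}$ act on $N_K = V_K \oplus PV_K \oplus L_K$ by the isometry $(z,z^{-1},1)$. This action permutes the submodules counted by $G^{N_K}_{U_K,M_K}$. A submodule which is stable under some $z \neq \pm 1$ is graded, that is, it is the sum of its intersections with the three summands. Hence the number of ungraded submodules is divisible by $\frac12(|K|-1)$.

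A graded isotropic submodule is of the form $X \oplus P(V_K/V') \oplus Z$, where $X \subset V' \subset V_K$ and $Z \subset L_K$ is isotropic. Its reduction is $H(V'/X) \perp L_K \git Z$. The number of those of type $U$ with reduction $M$ is therefore $g'(|K|)$, where $g'$ is the coefficient of $[V] \otimes [L]$ in $\Delta^2[U] \star_P \rho[M]$, computed with the generic product and action.

Choose $e$ so that $2^e(g^N_{U,M} - g')$ has integer coefficients. Its value at $1$ is then divisible by $\frac12(|K|-1)$ for every $K \in \fK$, and so is zero. This proves \eqref{eq:green}. The same argument, applied to the action $(z,1)$ on a direct sum of two modules, shows that $\Delta$ is multiplicative.
\end{proof}

By the Milnor--Moore theorem, $\sH$ is the enveloping algebra $\mathcal{U}(\fn)$ of its primitive Lie algebra $\fn$, which has the indecomposables as a basis; compare \cite{Rin92}.

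\subsection{Induction from the coinvariants}

Let $\fn$ now be any Lie algebra over a field of characteristic zero, with an anti-involution $P$. Denote the eigenspaces of $P$ by $\fn^{\pm}$. Then $\fn^-$ is the fixed subalgebra of the involution $-P$. Young observed that \eqref{eq:green} makes the coinvariants a representation of $\fn^-$ \cite[\S 2.5]{Y18}. The next result shows that this representation determines the whole module. It is analogous to the fundamental theorem of Hopf modules and to Blattner's imprimitivity theorem \cite{Bla}.

\begin{Thm}
\label{thm:induced}
Let $\sM$ be a left module and left comodule over $\mathcal{U}(\fn)$ which satisfies \eqref{eq:green}, and let $\sW = \{m \in \sM \mid \rho(m) = 1 \otimes m\}$. Then the action map
\[
\mathcal{U}(\fn) \otimes_{\mathcal{U}(\fn^-)} \sW \longrightarrow \sM
\]
is an isomorphism.
\end{Thm}

\begin{proof}
If $x \in \fn$ and $\rho(m) = \sum a \otimes m'$, then \eqref{eq:green} gives
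\begin{equation}
\label{eq:primitive}
\rho(x \star m) = \sum (xa + aP(x)) \otimes m' + \sum a \otimes x \star m'.
\end{equation}
In particular, $\fn^-$ preserves $\sW$. Let $\mathcal{U}_n$ be the standard filtration of $\mathcal{U}(\fn)$. The subspaces $\sM_n = \rho^{-1}(\mathcal{U}_n \otimes \sM)$ exhaust $\sM$, with $\sM_0 = \sW$, and $\rho$ induces injections
\[
\sigma_n: \sM_n/\sM_{n-1} \to S^n\fn \otimes \sM.
\]
We claim that the image of $\sigma_n$ lies in $S^n\fn^+ \otimes \sW$. For $m \in \sM_n$, consider the identity
\[
(\Delta \otimes \mathrm{id})\rho(m) = (\mathrm{id} \otimes \rho)\rho(m).
\]
Projecting the first factor to $\mathcal{U}_n/\mathcal{U}_{n-1}$ shows that $\sigma_n(m) \in S^n\fn \otimes \sW$. Next, the right hand side is fixed by applying $P$ to the first factor, and hence so is the left hand side. The symbol of the left hand side in $\fn \otimes S^{n-1}\fn \otimes \sM$ is the differential of the polynomial $\sigma_n(m)$. This differential therefore lies in $\fn^+ \otimes S^{n-1}\fn \otimes \sM$, which proves the claim.

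For $x \in \fn^+$ and $m \in \sM_n$, equation \eqref{eq:primitive} gives $x \star m \in \sM_{n+1}$ and $\sigma_{n+1}(x \star m) = 2x\,\sigma_n(m)$. Hence
\[
\sigma_n(x_1 \cdots x_n \star m) = 2^n x_1 \cdots x_n \otimes m, \qquad x_i \in \fn^+, \; m \in \sW.
\]
It follows that the ordered monomials in a basis of $\fn^+$, applied to a basis of $\sW$, form a basis of $\sM$. By the Poincar\'e--Birkhoff--Witt theorem, they also form a basis of the induced module.
\end{proof}

The hypotheses of Theorem \ref{thm:induced} are verified in \cite{Y18} for the Hall module of $\mathsf{Rep}_{\mathbb{F}_1}(Q)$ and for the constructible Hall module $\mathbb{M}_Q^{\mathrm{ind}}$, where $Q$ is any quiver with involution. These modules are therefore induced from their coinvariants. In finite type we can also return from the classical limit to the generic Hall module.

\begin{Cor}
\label{cor:pbw}
Suppose that $\cA$ has $a$ orthogonal and $b$ unitary indecomposables.
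\begin{enumerate}
\item The classical limit of $\mathcal{M}(t)$ is induced from a representation $\sW$ of $\fn^-$ of dimension $4^a 2^b$. A basis of $\sW$ is given by the types without a non-zero hyperbolic summand.
\item Order the $P$-orbits of indecomposables $Y$. The ordered monomials in the elements $[Y] + [PY]$, applied to these $4^a2^b$ types, form a basis of $\mathcal{M}(t) \otimes \mathbb{Q}(t)$.
\end{enumerate}
\end{Cor}

\begin{proof}
The description of the coinvariants is immediate from the definition of $\rho$. By Lemma \ref{lem:radical}, a form has no hyperbolic summand if and only if all its multiplicity spaces are anisotropic. Over a finite field there are four anisotropic symmetric forms, two Hermitian ones and one alternating one, counting zero in each case. So (i) follows from Theorems \ref{thm:green} and \ref{thm:induced}.

The module $\mathcal{M}(t)$ is graded by composition length, with pieces of finite rank, and the elements in (ii) are homogeneous. By the proof of Theorem \ref{thm:induced}, they specialize to a basis at $t=1$. In each degree, their determinant is thus a non-zero polynomial.
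\end{proof}

\subsection{Euler characteristics}

Finally, we compare with the constructible theory. Suppose that $\Lambda$ is a $k$-algebra with $D_Y = k$ for all $Y$, and let $\fK$ be the set of extensions of even degree. Given a module $U$ and forms $M,N$ over $k$, let $\mathcal{G}^N_{U,M}$ be the variety of isotropic submodules of $N$ which, over $\overline{k}$, are isomorphic to $U$ and have reduction isomorphic to $M$. Over $\overline{k}$, isomorphic forms are isometric.

\begin{Cor}
The compactly supported $\ell$-adic Euler characteristic of $\mathcal{G}^N_{U,M}$ is
\[
\sum_{M'} g^N_{U,M'}(1),
\]
where $M'$ runs over the types with the same underlying module as $M$.
\end{Cor}

\begin{proof}
By the Noether--Deuring theorem and Theorem \ref{thm:main}, the variety has $\sum_{M'} g^N_{U,M'}(q^{2n})$ points over $\mathbb{F}_{q^{2n}}$ for every $n \geq 1$. By the Grothendieck trace formula, the coefficient of $t^i$ in this polynomial is the virtual multiplicity of $q^{2i}$ as an eigenvalue of the Frobenius of $\mathbb{F}_{q^2}$, and all other eigenvalues cancel. The sum of the coefficients is therefore the Euler characteristic.
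\end{proof}

For a Dynkin quiver with involution, the varieties $\mathcal{G}^N_{U,M}$ can be defined over $\mathbb{Q}$, and their Euler characteristics are unchanged by reduction modulo almost all primes. The corollary then expresses the structure constants of the constructible Hall module of \cite[\S 3.3]{Y18} as values at $t=1$ of Hall polynomials.

\end{document}
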